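\documentclass{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\Prho}{\mathbb{P}\rho}

\title[The Diophantine equation $x^2+y^3=z^{3n}$]
{Heegner points and the Diophantine equation $x^2+y^3=z^{3n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that for every sufficiently large integer $n$, the only
solutions of $x^2+y^3=z^{3n}$ in nonzero coprime integers come from
Catalan's identity $3^2-2^3=1$. For prime $n$ this was known when
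$n\equiv1\pmod 8$. The other primes lead to rational points on
modular curves of nonsplit Cartan type, where the usual quotients of
rank zero are not available. We use quotients of rank one instead,
comparing the $2$-adic logarithm of a hypothetical point with that of
a Heegner point.
\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Darmon and Granville \cite{DG}, the generalized Fermat
equation $x^p+y^q=z^r$ has finitely many solutions in nonzero coprime
integers for each fixed signature with $1/p+1/q+1/r<1$. The
Fermat--Catalan conjecture predicts that finitely many triples
$(x^p,y^q,z^r)$ account for all these signatures together. A proof by
OpenAI that there are no solutions with $p,q,r\geq3$ has recently been
announced; see \cite[Section 1.3]{Chiba}. That statement does not cover
signatures with an exponent $2$, to which all known solutions belong.

Dahmen \cite{Dahmen}, in his study of $x^2+y^{2n}=z^3$, points out that
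the family $x^2+y^3=z^m$ is considerably more difficult. It has the
solution $(3,-2,1)$ for every $m$, so no local argument can dispose of
it. This paper concerns the exponents $m$ divisible by $3$, that is,
\begin{equation}\label{main}
x^2+y^3=z^{3n},\quad x,y,z\in\Z,\quad xyz\neq0,\quad \gcd(x,y,z)=1.
\end{equation}

\subsubsection*{Previously known results.}
The equation $x^2+y^3=z^m$ has been solved for several small $m$; see
the survey \cite{RG}. For prime $m$, Freitas, Naskr\k{e}cki and Stoll
\cite{FNS} reduce it to rational points on twists of $X(m)$ attached to
seven elliptic curves.

The closest earlier work is that of Bennett, Chen, Dahmen and Yazdani
\cite{BCDY}. Using $\Q$-curves, they show that (\ref{main}) has only the
Catalan solution when $n$ is a prime with $n\equiv1\pmod8$. These are
the primes that split in both $\Q(i)$ and $\Q(\sqrt{-2})$, the fields
of complex multiplication (CM) attached to the solutions $(0,1,1)$ and
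$(3,-2,1)$. At an inert prime the mod-$n$ representation has image in
the normalizer of a nonsplit Cartan subgroup. Darmon and Merel
\cite{DM} and Ellenberg \cite{Ell} treat such images by finding a
quotient of rank zero of a modular Jacobian. For the curves that occur
here, the relevant root numbers are $-1$.

\subsubsection*{New results.}
We remove the congruence condition for all large exponents.

\begin{theorem}\label{thm main}
There is a constant $n_0$ such that for every integer $n\geq n_0$, every
solution of (\ref{main}) has $(x,y,z^{3n})=(\pm3,-2,1)$.
\end{theorem}

Together with \cite{DG}, this proves the Fermat--Catalan conjecture for
the equations (\ref{main}) with $n\geq3$. We do not compute $n_0$, so
(\ref{main}) remains unsolved for finitely many $n$.

The main ingredient is a statement about Galois representations. Let
$K:=\Q(\sqrt3)$, and let $v$ be the valuation on $\overline{\Q}_2$ with
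$v(2)=1$. Write $\Prho_p^E$ for the projective mod-$p$ representation of
an elliptic curve $E$. The curves
\[E_1:Y^2=X^3+3X,\qquad E_2:Y^2=X^3+4X^2+2X\]
have $j$-invariants $1728$ and $8000$, and CM by $\Z[i]$ and
$\Z[\sqrt{-2}]$.

\begin{theorem}\label{thm cartan}
The following hold for all sufficiently large primes $p$.
\begin{enumerate}
\item[(a)] If $p\equiv3\pmod4$, there is no elliptic curve $E/\Q$
without CM such that $v(j(E))\geq6$ and $\Prho_p^E\simeq\Prho_p^{E_1}$.
\item[(b)] If $p\equiv5,7\pmod8$, there is no elliptic curve $E/K$
without CM, $2$-isogenous over $\overline\Q$ to its Galois conjugate,
such that $v(j(E))\geq6$ and $\Prho_p^E\simeq\Prho_p^{E_2}|_{G_K}$.
\end{enumerate}
\end{theorem}

The curve $E_1$ is 288a1, one of the seven curves of \cite{FNS}. Part
(a) eliminates it for all large prime exponents, with the following
consequence.

\begin{corollary}\label{cor}
For all sufficiently large primes $p$, the equation $x^2+y^3=z^p$ has no
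solution in nonzero coprime integers with $9\mid x$.
\end{corollary}

To prove Theorem \ref{thm cartan} we attach a divisor to $E$. By
Kolyvagin's method, its components are proportional to those of a
Heegner divisor. Both divisors are sums of differences of points in the
same supersingular residue disc at $2$. This lets us compute their
logarithms modulo $2$, uniformly in $p$, and see that they are not
proportional.

Several of the tools have precedents. Heegner points on nonsplit Cartan
curves are studied in \cite{KP}, and rank one quotients are used for
Chabauty's method in \cite{DLF}. The comparison of logarithms is
Chabauty's method after restriction of scalars, as in \cite{Siksek}.
Congruences modulo $2$ between Heegner points of quadratic twists appear
in \cite{KL}. The use of $\Q$-curves over $K$ for (\ref{main}) is due to
\cite{BCDY}, but we do not rely on the results of that paper.

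\section{A modular approach to $x^2+y^3=z^{3p}$}\label{sec modular}

In this section we deduce Theorem \ref{thm main} and Corollary \ref{cor}
from Theorem \ref{thm cartan}. Throughout, $p$ is a large prime and a
bar denotes conjugation in $K$. By Euler's work on $X^2=Y^3\pm1$, a
solution of (\ref{main}) with $|z|=1$ is the Catalan solution.

\begin{lemma}\label{lem descent}
Let $(x,y,z)$ solve (\ref{main}) with $n=p\geq17$. There are coprime
integers $s,t$ of opposite parity such that $\pm z^p=\alpha\bar\alpha$,
where $\alpha=M+V\sqrt3$, $\gcd(M,V)=1$, $3\nmid M$, and one of the
following holds.
\begin{enumerate}
\item[(II)] $M=(s-t)^2$ and $V=2st$.
\item[(III)] $M=2t^2$ and $V=t^2-es^2$ with $e=\pm1$. Moreover
$x=\pm6st(3s^4+t^4)$ and $y=-e(3s^4+6es^2t^2-t^4)$.
\end{enumerate}
In particular $\gcd(z,6)=1$.
\end{lemma}

\begin{proof}
We have $(-y)^3+(z^p)^3=x^2$. By Mordell's parameterization
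\cite[Section 14.3.1]{Cohen}, the set $\{-y,z^p\}$ is one of the
following, with $s,t$ coprime:
\begin{enumerate}
\item[(I)] $\{s(s^3+8t^3),\ -4t(s^3-t^3)\}$, with $s$ odd and $3\nmid s-t$;
\item[(II)] $\{(s-t)^4-12s^2t^2,\ 2(s^4+2s^3t+2st^3+t^4)\}$, with
$\gcd(s-t,6)=1$;
\item[(III)] $\{t^4+6s^2t^2-3s^4,\ 3s^4+6s^2t^2-t^4\}$, with $s-t$ odd,
$3\nmid t$ and $x=\pm6st(3s^4+t^4)$.
\end{enumerate}
The second entry in (II) is twice an odd number, so it is not $z^p$.
Thus (II) and (III) give the two stated cases.

Consider (I). If $z^p$ is the first entry, then $s^3+(2t)^3$ is a $p$-th
power prime to $3$. If it is the second entry and $t$ is even, the same
holds for $s^3-t^3$. But for $p\geq17$, a nonzero $p$-th power that is a
sum of two nonzero coprime cubes is divisible by $3$
\cite[Th\'eor\`eme 6.1]{Kraus}. If $z^p$ is the second entry and $t$ is
odd, then $s^2+st+t^2=A^p$ and $s-t=2^{p-2}B^p$. Hence
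\[A^p+2^{p-6}(-2B^2)^p=3\bigl((s+t)/2\bigr)^2.\]
This is impossible, since by \cite[Theorem 1.2]{BS} the equation
$X^p+2^aY^p=3Z^2$ with $a\geq2$ and $p\geq7$ has no nonzero pairwise
coprime solutions with $XY\neq\pm1$.
\end{proof}

Put $(m,\beta):=(4(s-t),2\alpha)$ in case (II) and
$(m,\beta):=(4t,\alpha)$ in case (III). Then $m^2=4(\beta+\bar\beta)$.
Consider the Frey curve
\[\EE:Y^2=X^3+mX^2+\beta X.\]
It has discriminant $64\beta^2\bar\beta$ and
\begin{equation}\label{tau}
j=(\tau+16)^3/\tau,\qquad \tau=64\bar\alpha/\alpha .
\end{equation}
So $v(j(\EE))=6$. The quotient of $\EE$ by $(0,0)$ is the twist of
$\overline\EE$ by $-2$. At odd primes $\EE$ is semistable, the valuation
of its discriminant is divisible by $p$, and it has bad reduction
exactly at the primes dividing $z$. In particular it has no CM if
$|z|>1$. Modulo $\sqrt3$ we have $j(\EE)\equiv8000$, so the reduction is
ordinary, with Frobenius in $\Q(\sqrt{-2})$.

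We also use the Frey curve $E_{x,y}:Y^2=X^3+3yX-2x$, which has
$j=1728y^3/(x^2+y^3)$. Suppose $x^2+y^3$ is a nonzero $p$-th power,
$\gcd(x,y)=1$ and $p>163$. By \cite[Section 2]{FNS}, a quadratic twist
of $E_{x,y}$ by a divisor of $6$ has the same mod-$p$ representation as
one of
\begin{equation}\label{seven}
\text{27a1, 54a1, 96a1, 288a1, 864a1, 864b1, 864c1.}
\end{equation}

Let $K^{\rm nr}$ be the maximal unramified extension of $\Q_2(\sqrt3)$,
and let $\zeta$ be a primitive cube root of unity. The elements $-1$,
$3$, $\zeta$ and all units congruent to $1$ modulo $4$ are squares in
$K^{\rm nr}$. The elements $\sqrt{-3}$ and $2\sqrt{-3}$ are not.

\begin{lemma}\label{lem inertia}
Let $E/K$ have $j$-invariant $j\neq0,1728$ given by (\ref{tau}). Let
$h\in K^{\rm nr}$ be the cube root of $\bar\alpha/\alpha$ with
$v(h-1)>0$. For every odd $p$, the extension of $K^{\rm nr}$ cut out by
$\Prho_p^E$ is generated by the square roots of $(h+1)(h+\zeta)$ and
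$(h+1)(h+\zeta^2)$.
\end{lemma}

\begin{proof}
The curve has potentially good reduction, so the extension does not
depend on $p$. For $p=3$, put $\gamma:=(16h^3+4)/h$, a cube root of $j$.
Solving the $3$-division polynomial by its resolvent shows that the
extension is generated by the square roots of
$(\gamma-12)(\gamma-12\zeta^{\pm1})$. Now use
$\gamma-12\zeta^k=4(\zeta^kh+1)(2\zeta^kh-1)^2/h$.
\end{proof}

\begin{proposition}\label{prop CM}
For all large $p$, a solution of (\ref{main}) with $n=p$ and $|z|>1$
satisfies $\Prho_p^\EE\simeq\Prho_p^{E_2}|_{G_K}$ or
$\Prho_p^{E_{x,y}}\simeq\Prho_p^{E_1}$.
\end{proposition}

\begin{proof}
Suppose there are counterexamples for infinitely many $p$. We may assume
that they all belong to the same case of Lemma \ref{lem descent}.

\emph{Step 1: a fixed curve.} The curves $\EE$ are modular \cite{FLS}.
For large $p$ their mod-$p$ representations are irreducible, and arise
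from Hilbert newforms of weight two whose level is a bounded power of
the prime above $2$ \cite[Theorems 6 and 7]{FS}. Passing to a
subsequence, we may assume that they arise from one newform $\mathfrak f$.

Fix an odd prime $\qq$ of $K$. By the Hasse bound, for large $p$ the
curve $\EE$ has good reduction at $\qq$ and
$a_\qq(\EE)=a_\qq(\mathfrak f)$. Hence $\mathfrak f$ has rational
eigenvalues, and its conjugate is its twist by $-2$. So a twist of
$\mathfrak f$ is a base change from $\Q$, and the Galois representations
of $\mathfrak f$ occur in an abelian variety over $K$. As the eigenvalues
are rational and $K$ has a real place, they belong to an elliptic curve
$F/K$. This curve has good reduction away from $2$, and $\overline F$ is
isogenous to the twist of $F$ by $-2$.

The reduction of $F$ modulo $\sqrt3$ is ordinary with Frobenius in
$\Q(\sqrt{-2})$. So if $F$ has CM, it is isogenous to a quadratic twist
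of $E_2$, and the first alternative holds. We may therefore assume that
$F$ has no CM.

\emph{Step 2: the degree.} Let $\iota:F\to\overline F$ be a cyclic
isogeny, of degree $D$ say. It is defined over $K(\sqrt{-2})$. Let
$q\nmid 2D$ be inert in $K$, and let $\pi$ be the Frobenius of $F$ over
$\F_{q^2}$. Compose the $q$-power Frobenius isogeny with the dual of
$\iota$. The result is an endomorphism with square $\pm D\pi$. The same
construction for $\EE$ gives a square root of $\pm2\pi$. So if $\Q(\pi)$
is quadratic and different from $\Q(\sqrt{-2D})$, then $2D$ is a square.

Such a $q$ exists. Take a large prime $\ell$ split in $\Q(\sqrt{-2D})$.
The representation $\Prho_\ell^F$ is surjective by Serre's open image
theorem, and it extends to $G_\Q$ by means of $\iota$. By Chebotarev's
theorem, the Frobenius at some inert $q$ has image of order $\ell+1$.
Then $\Q(\pi)$ is a quadratic field in which $\ell$ is inert.

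Thus $D=2D_1^2$. Dividing $F$ by the subgroup of order $D_1$ of
$\ker\iota$, we may assume that $D=2$.

\emph{Step 3: the candidates.} The function $\tau$ in (\ref{tau}) is a
coordinate on $X_0(2)$, and the Fricke involution is
$\tau\mapsto4096/\tau$. By Hilbert's Theorem 90, $j(F)$ is given by
(\ref{tau}) for some $\alpha_0=M_0+V_0\sqrt3$ with $M_0,V_0$ coprime.
Ordinary reduction at $\sqrt3$ gives $3\nmid M_0$. Integrality of $j(F)$
and its conjugate at odd primes gives
$\alpha_0\bar\alpha_0\in\{1,-2\}$.

In the notation of Lemma \ref{lem inertia}, the elements $h+\zeta^{\pm1}$
are units and $v(h+1)=v(2M/\alpha)$. This valuation is an integer for
$\EE$. It would be $1/2$ for $F$ if $\alpha_0\bar\alpha_0=-2$, and the
two curves would cut out different extensions of $K^{\rm nr}$. Hence
$M_0^2-3V_0^2=1$.

Next, $j(F)-1728=(\tau+64)(\tau-8)^2/\tau$ and
$\tau+64=128M_0/\alpha_0$. Since $j-1728$ has even valuation at primes of
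good reduction, $|M_0|$ is a square or twice a square. The equation
$U^4-3V^2=1$ has no solution in positive integers \cite{Cohn}, and
$4U^4-3V^2=1$ has only one \cite{BW}. As $V_0=0$ gives $j(F)=8000$, we
are left with $\alpha_0=2\pm\sqrt3$ up to sign.

\emph{Step 4: the last candidate.} For $F$ we now have
$h^3+1=4(2\mp\sqrt3)$ and $h\equiv-1\pmod4$. Since
$2\mp\sqrt3=(1\mp\sqrt3)^2/2$, the square class of $(h+1)(h+\zeta)$ is
$2\sqrt{-3}$. In case (II) the curve $\EE$ has $h\equiv1\pmod8$, so both
classes in Lemma \ref{lem inertia} equal $2$. This excludes case (II).

In case (III) we use the inert prime $5$. The Hasse invariant
$m^2+2\beta$ shows that $5\mid a_5(\EE)$ if and only if $5\mid V$. The
group $\EE(\F_{25})$ has order divisible by $4$ if and only if $\beta$ is
a square in $\F_{25}$. So $a_5(\EE)\equiv2\pmod4$ if and only if
$\alpha\bar\alpha$ is a square modulo $5$.

Up to conjugation and quadratic twist, $F$ is the curve $\EE$ for
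$(s,t)=(0,1)$. Hence our solutions have $5\nmid V$, and
$\alpha\bar\alpha=t^4+6es^2t^2-3s^4$ is a square modulo $5$. If
$es^2\equiv t^2$ then $5\mid V$. If $es^2\equiv-t^2$ or $t\equiv0$, then
$\alpha\bar\alpha\equiv2$. Therefore $5\mid s$. Then $E_{x,y}$ reduces to
$Y^2=X^3\pm3X$ modulo $5$, and $a_5(E_{x,y})=\pm4$. The only curve in
(\ref{seven}) with $a_5=\pm4$ is 288a1. So the second alternative holds,
a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm main}]
First let $n=p$ be a large prime and suppose $|z|>1$. Then $z$ has a
prime factor $\geq5$, at which $\EE$ and $E_{x,y}$ have multiplicative
reduction. Both $j$-invariants have $v(j)\geq6$.

Suppose the first alternative of Proposition \ref{prop CM} holds. For
$p\equiv5,7\pmod8$ this contradicts Theorem \ref{thm cartan}(b). For
$p\equiv1,3\pmod8$, the extension of $\Prho_p^\EE$ to $G_\Q$ has image in
the normalizer of a split Cartan subgroup. By
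\cite[Proposition 3.4]{Ell}, for $p>13$ this forces potentially good
reduction at all primes not dividing $6$, a contradiction.

Suppose the second alternative holds. For $p\equiv3\pmod4$ this
contradicts Theorem \ref{thm cartan}(a). For $p\equiv1\pmod4$ the image
normalizes a split Cartan subgroup, which for $p>13$ forces CM by
\cite{BPR}.

So there is a $p_0\geq3$ such that $|z|=1$ whenever $n$ has a prime
factor greater than $p_0$. Any other $n\geq3$ is divisible by $4$ or by
an odd prime $\leq p_0$. By \cite{DG}, only finitely many values
$z^{3n}$ occur for these $n$. Hence $|z|=1$ for all large $n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
If $9\mid x$, then $|z|>1$ and $E_{x,y}$ has Kodaira type III at $3$, so
inertia at $3$ acts through a group of order $4$. In (\ref{seven}) only
288a1 has this property. Hence $\Prho_p^{E_{x,y}}\simeq\Prho_p^{E_1}$.
The image of inertia at $2$ under $\Prho_p^{E_1}$ has even order (see the
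proof of Lemma \ref{lem divisors}). So $E_{x,y}$ is not potentially
multiplicative at $2$, and $z$ is odd. We conclude as in the second
alternative above.
\end{proof}

\section{Extra information from Heegner points}

We now prove Theorem \ref{thm cartan}, treating both parts together.
Suppose that $E$ is a counterexample. Put
\begin{center}
\begin{tabular}{c|cccc}
 & $E_0$ & $K_0$ & $\theta$ & $\mu_0$\\ \hline
(a) & $E_1$ & $\Q(i)$ & $1+i$ & $1+\sqrt3$\\
(b) & $E_2$ & $\Q(\sqrt{-2})$ & $\sqrt{-2}$ & $-(2+\sqrt{-2})/3$
\end{tabular}
\end{center}
In both cases $p$ is inert in $K_0$ and $p\not\equiv1\pmod8$.

\subsection{The modular curve at $2$.}
Let $X/\Q$ be the compactified moduli curve of pairs consisting of an
elliptic curve and a basis of its $p$-torsion up to scalars. It has two
geometric components, both isomorphic to $X(p)$, and good reduction at
$2$. The group $G:=\mathrm{PGL}_2(\F_p)$ acts on the right. For a point
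$Q$ and a subgroup $T$ of order prime to $p$ of the underlying curve,
$Q/T$ denotes the quotient with the induced basis.

Fix a point $P_0$ above $E_0$. It gives $\rho_0:G_\Q\to G$, representing
$\Prho_p^{E_0}$, with $\sigma P_0=P_0\rho_0(\sigma)$. The endomorphisms
of $E_0$ give a cyclic subgroup $C\subset G$ of order $p+1$, and we
regard those of degree prime to $p$ as elements of $C$. The normalizer
$N$ of $C$ is the centralizer of the involution in $C$. This involution
is $i$ in case (a) and $\theta$ in case (b). For large $p$ we have
$\rho_0(G_{K_0})=C$ and $\rho_0(G_K)=N$.

Fix an embedding $\overline\Q\subset\overline\Q_2$, and let $W$ be the
ring of Witt vectors of $k:=\overline\F_2$. The reduction $s_0$ of $P_0$
is supersingular. The endomorphisms of degree $1$ and $2$ of the reduced
curve form, modulo scalars, a group $S_4\subset G$ containing $\theta$.
This group also permutes the four lines in the $3$-torsion faithfully.
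The stabilizer of $s_0$ in $G$ is $A_4$, and $G$ is transitive on
supersingular points. Dividing $s_0$ by the kernel of Frobenius gives
$s_0\theta$. We write $V_4$ for the Klein subgroup of $A_4$.

The Hesse cubic $X^3+Y^3+Z^3=3\mu XYZ$ over $W[[\mu]]$ has
\[j(\mu)=27\mu^3(\mu^3+8)^3/(\mu^3-1)^3\]
and is the universal deformation of the supersingular curve. A basis of
its $p$-torsion defines an isomorphism $\Delta$ from the disc $v(\mu)>0$
onto a supersingular residue disc of $X$. We call such a map a
\emph{chart}. Two charts of the same residue disc differ by an element of
the group $A_4$ generated by $\mu\mapsto\zeta\mu$ and
$\mu\mapsto(\mu+2)/(\mu-1)$. Modulo $2$, the derivative at $0$ is a
character of $A_4$ with kernel $V_4$. Note that $v(j(\mu))\geq6$ if and
only if $v(\mu)\geq1/2$.

For each chart $\Delta$ there is a chart $\Delta'$, with
$\Delta''=\Delta$, such that the three points $2$-isogenous to
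$\Delta(\mu)$ are the points $\Delta'(\nu)$ with
\begin{equation}\label{modeq}
\nu^3-3\mu^2\nu^2+3\mu\nu+\mu^3-2=0 .
\end{equation}
This is the classical modular equation of the Hesse pencil. It is
parameterized by $\mu=(\lambda^3+2)/3\lambda$ and
$\nu=(4-\lambda^3)/3\lambda^2$, and it reduces to
$(\nu-\mu^2)(\nu^2-\mu)=0$ modulo $2$.

We have $j(\mu_0)=j(E_0)$. From now on $\Delta$ is a chart with
$\Delta(\mu_0)=P_0$. The ring $\OO:=W[\mu_0]$ is a ramified quadratic
extension of $W$ with uniformizer $\mu_0$. Let $\mathcal I$ be the
absolute Galois group of its fraction field.

Let $T_0:=\ker\theta$, and let $T_1,T_2$ be the other subgroups of order
$2$ of $E_0$. Write $P_0/T_l=\Delta'(\nu_l)$. Since $P_0/T_0=P_0\theta$,
we have $\nu_0\in\OO$ and $v(\nu_0)=1/2$. By (\ref{modeq}),
\[\nu_1+\nu_2=3\mu_0^2-\nu_0,\qquad
\nu_1\nu_2=3\mu_0-\nu_0(\nu_1+\nu_2),\]
and both have valuation $1/2$. So $\nu_1$ and $\nu_2$ are conjugate
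uniformizers of a ramified quadratic extension $\OO'$ of $\OO$. Their
difference $d:=\nu_1-\nu_2$ has $v(d)=1/2$.

\subsection{Two divisors.}
Choose $P\in X$ above $E$ so that $\sigma P=P\rho_0(\sigma)$ for all
$\sigma$ fixing the base field of $E$. In case (b), let $P'$ be the
$2$-isogenous point above the conjugate curve. Put
\[R:=P-Pi\ \text{ in case (a)},\qquad R:=P-P'\theta\ \text{ in case (b)}.\]
For a line $U\subset E_0[3]$ put
\[H_0:=P_0/T_1-P_0/T_2,\qquad H_U:=P_0/(T_1+U)-P_0/(T_2+U).\]
In case (a), let $\mathcal U$ be the set of all four lines. They form a
torsor under $\F_9^*/\F_3^*$, and we choose signs $\epsilon_U=\pm1$ on
which this group acts by its quadratic character. In case (b), put
$\gamma:=1+\sqrt{-2}$. Let $\mathcal U$ consist of the two lines other
than $\ker\gamma$ and $\ker\bar\gamma$, and give them opposite signs. Our
Heegner divisor is
\[H:=\sum_{U\in\mathcal U}\epsilon_UH_U.\]
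Let $\eta$ be the trivial character in case (a) and the quadratic
character of $K$ in case (b).

\begin{lemma}\label{lem divisors}
For $\mathfrak d\in\{R,H\}$ and $\sigma\in G_{K_0}$ we have
$\sigma\mathfrak d=\eta(\sigma)\,\mathfrak d\rho_0(\sigma)$. In case (a)
also $\mathfrak d\,i=-\mathfrak d$. Furthermore,
\[R=\bigl(\Delta(x_1)-\Delta(x_2)\bigr)c_0\]
for some $c_0\in C$ and distinct conjugate elements $x_1,x_2\in\OO'$ of
valuation $\geq1/2$.
\end{lemma}

\begin{proof}
In both cases $G_{K_0}$ acts on the signs $\epsilon_U$ through the
determinant of $E_0[3]$, which is the character of $\Q(\sqrt{-3})$. It
permutes $T_1,T_2$ through the character of $\Q(\sqrt{-3})$ in case (a)
and of $\Q(\sqrt2)$ in case (b). The product is $\eta$ on $G_{K_0}$. In
case (a), $i$ swaps $T_1,T_2$ and preserves the signs. This proves the
claims about $H$.

Let $s=s_0g$ be the reduction of $P$, which is supersingular because
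$v(j(E))>0$. Every $\sigma\in\mathcal I$ fixes $s$ and
$P_0=\Delta(\mu_0)$.

\emph{Case (a).} The Galois action on $R$ is clear. For
$\sigma\in\mathcal I$ we have $\rho_0(\sigma)\in\{1,i\}$, the stabilizer
of $P_0$. As $\sigma$ fixes $T_1$ and $T_2$, it swaps $\nu_1,\nu_2$
exactly when $\rho_0(\sigma)=i$. So $P$ is defined over $\OO'$, with
conjugate $Pi$. Hence $si=s$, and $gig^{-1}$ is an involution in $A_4$.
All of these are conjugate under $A_4$, so $g\in A_4N$.

\emph{Case (b).} Extend $\rho_0|_{G_K}$ to a homomorphism
$\rho:G_\Q\to G$ by setting $\sigma P=P'\rho(\sigma)$ for
$\sigma\notin G_K$. For such $\sigma$ we also have
$\sigma P'=P\rho(\sigma)$. The element $\rho_0(\sigma)^{-1}\rho(\sigma)$
centralizes $\rho_0(G_K)=N$. So it lies in $\{1,\theta\}$, and it does
not depend on $\sigma\notin G_K$.

Here $P_0$ has trivial stabilizer, so $\rho_0(\mathcal I)=1$. Thus $\OO'$
is the extension generated by $\sqrt2$, or equivalently by $\sqrt3$. Take
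$\sigma\in\mathcal I$ with $\sigma\sqrt3=-\sqrt3$. Then $P'\rho(\sigma)$
reduces to $s$, whereas $P'$ reduces to $s_0\theta g\neq s$. Therefore
$\rho(\sigma)=\theta$, and $\rho=\rho_0\theta$ outside $G_K$. This gives
the Galois action on $R$. It also shows that $P$ is defined over $\OO'$,
with conjugate $P'\theta$. From $s_0\theta g\theta=s_0g$ we see that
$g\theta g^{-1}$ is a transposition in $S_4$. All of these are conjugate
under $A_4$, so again $g\in A_4N$.

In both cases $V_4$ contains an element of $N\setminus C$. Hence
$s\in s_0N=s_0C$, and $P=\Delta(x_1)c_0$ with $c_0\in C$ and
$x_1\in\OO'$. We have $v(x_1)\geq1/2$ because $v(j(E))\geq6$. Finally
$R\neq0$ because $E$ has no CM.
\end{proof}

In particular, $R$ and $H$ have degree zero on each component of $X$.

\subsection{Choosing an eigenform.}
Let $\psi\neq1$ be a character of $\F_p^*$ of odd order, and let
$f\in S_2(\Gamma_0(p),\psi^2)$ be a newform. It has no CM, since a CM
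form of weight two cannot have prime level. The twist of $f$ by
$\psi^{-1}$ has trivial central character. It contributes a $G$-stable
space $\Pi$ of regular differentials on $X$, on which the Hecke operator
$\mathbf T_\ell$ acts by $a_\ell:=a_\ell(f)/\psi(\ell)$ for $\ell\neq p$.
We take coefficients in the ring of integers $\Lambda$ of a large finite
extension of $W[1/2]$, with maximal ideal $\mm$.

\begin{lemma}\label{lem form}
Let $\Sigma\subset k$ be finite. For all large $p\not\equiv1\pmod8$ we
can choose $f$ so that $a_3\notin\mm$ and $a_2\bmod\mm\notin\Sigma$.
\end{lemma}

\begin{proof}
Lift $Y\prod_{\lambda\in\Sigma}(X-\lambda)$ to a polynomial $Q(X,Y)$ over
$W$ that is monic in $X$. By the Hecke relations,
\[Q(a_2,a_3)=\sum_nq_n\,a_n(f)/\psi(n).\]
This is a finite sum with coefficients $q_n\in W$ independent of $p$ and
$f$. Its largest index $n_1$ exceeds $1$, and $q_{n_1}=1$.

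For $p>4n$, the Eichler--Selberg formula \cite[Chapter 12]{CS} gives the
trace of $\mathbf T_n/\psi(n)$ on $S_2(\Gamma_0(p),\psi^2)$ as
\[\delta_n\frac{p+1}{12}
-\frac12\sum_{t^2<4n}\mathsf H(4n-t^2)\sum_{u}\psi\Bigl(\frac{u^2}n\Bigr)
-\sum_{e\mid n}\min\Bigl(e,\frac ne\Bigr)\psi\Bigl(\frac{e^2}n\Bigr).\]
Here $\delta_n$ is $1$ for squares and $0$ otherwise, $\mathsf H$ is the
Hurwitz class number, and $u$ runs over the roots of $u^2-tu+n$ in
$\F_p$.

Let $\Gamma$ be the largest quotient of odd order of $\F_p^*$; the kernel
has order at most $4$. We find
\[\sum_fQ(a_2,a_3)=\sum_{g\in\Gamma}m(g)\psi(g),\]
where $m$ does not depend on $\psi$ and has support of bounded size.
Apart from the term with $e=n=n_1$, every argument of $\psi$ above is the
reduction of a fixed algebraic number of complex absolute value less than
$n_1$. So for large $p$ none of them equals $n_1$ in $\Gamma$, and
$m(n_1)=-1$.

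Choose $g_0$ with $m(g_0)=0$. Multiply the last identity by
$\psi(n_1)^{-1}-\psi(g_0)^{-1}$, which vanishes for $\psi=1$, and sum
over $\psi$. The result is $-|\Gamma|$, a unit. Hence $Q(a_2,a_3)$ is a
unit for some $\psi\neq1$ and some $f$.
\end{proof}

\subsection{Rank one.}
Put $\mathcal R:=\Lambda[C]/(1+[i])$ and $\overline C:=C/\langle i\rangle$
in case (a). Put $\mathcal R:=\Lambda[C]$ and $\overline C:=C$ in case
(b). In both cases $\mathcal R/\mm\mathcal R=k[\overline C]$, and
$\theta$ is the unique involution of $\overline C$.

Let $\omega\in\Pi$ be integral, and let $\mathfrak d$ be a divisor of
degree zero on each component. Define
\[I(\mathfrak d):=\sum_c[c]\int_{\mathfrak dc}\omega,\]
where $c$ runs over fixed representatives of $\overline C$ in $C$, and
the integral is given by the $2$-adic logarithm of the Jacobian. We keep
the field of definition of $\mathfrak d$ separate from the coefficients.
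Thus $I(R)$ and $I(H)$ lie in $\OO'\otimes_W\mathcal R[1/2]$.

\begin{lemma}\label{lem rank}
For every homomorphism $\chi$ from $\mathcal R$ to an extension $L$ of
$\Lambda[1/2]$, the elements $\chi(I(R))$ and $\chi(I(H))$ of
$\OO'\otimes_WL$ are linearly dependent over $L$.
\end{lemma}

\begin{proof}
Let $J$ be the Jacobian of $X$, and let $A/\Q$ be the simple abelian
variety with real multiplication attached to $\Pi$. We use Nekov\'a\v r's
form of Kolyvagin's theorem \cite[Theorem 3.2]{Nek}. It applies to
modular curves of arbitrary level with trivial central character, and to
$A$ because $A$ has no CM. It says the following. Suppose a point of $X$
with CM by $K_0$ has an image in $A$ whose projection to the eigenspace
of a character of $G_{K_0}$ is not torsion. Then that eigenspace of
$A(\overline\Q)\otimes_{\mathrm{End}\,A}L$ has dimension one.

Write $\omega=\Phi^*\omega_A$, where $\Phi$ is an $L$-linear combination
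of homomorphisms $J\to A$ and $\omega_A$ is an eigendifferential. For
$\mathfrak d\in\{R,H\}$ put
\[\Phi_\chi(\mathfrak d):=\sum_{c\in C}\chi(c)\Phi(\mathfrak dc)
\in A(\overline\Q)\otimes_{\mathrm{End}\,A}L .\]
Up to a factor $1$ or $2$, its logarithm along $\omega_A$ is
$\chi(I(\mathfrak d))$. By Lemma \ref{lem divisors}, $\Phi_\chi(R)$ and
$\Phi_\chi(H)$ lie in the eigenspace of $\eta\cdot(\chi\circ\rho_0)^{-1}$.
If $\Phi_\chi(H)=0$ there is nothing to prove. Otherwise, since $H$ is
supported on CM points, the eigenspace has dimension one.
\end{proof}

\subsection{The logarithms modulo $2$.}
For a differential $\sum_{n\geq1}c_n\mu^{n-1}d\mu$ with $c_n\in\Lambda$
and conjugate points $y_1,y_2\in\OO'$ of the disc, we have
\[\int_{y_2}^{y_1}\sum_nc_n\mu^{n-1}d\mu=(y_1-y_2)\sum_nc_n\frac{u_n}n,
\qquad u_n:=\frac{y_1^n-y_2^n}{y_1-y_2}\in\OO.\]

\begin{lemma}\label{lem integrals}
The following congruences hold modulo $2$ in $\OO\otimes_W\Lambda$.
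\begin{enumerate}
\item For $(y_1,y_2)=(x_1,x_2)$ we have $\sum c_nu_n/n\equiv c_1+bc_2$,
where $b:=(x_1+x_2)/2\in\OO$.
\item For $(y_1,y_2)=(\nu_1,\nu_2)$ we have
$\mu_0\sum c_nu_n/n\equiv\mu_0c_1+h_2c_2+h_4c_4$, where $h_2\in\OO^*$ and
$h_4\in\OO$ are fixed.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $w_n:=y_1^n+y_2^n$, so that $u_{2n}=u_nw_n$.

(1) Write $x_1=r+r'\nu_1$ with $r,r'\in\OO$. Then $v(r),v(r')\geq1/2$, so
$v(w_1)\geq1$. Also $v(x_1x_2)\geq1$, so $v(w_2)\geq2$ and
$v(u_4/4)\geq1$. For $n=3$ and $n\geq5$ we have
$v(u_n/n)\geq(n-1)/2-v(n)\geq1$.

(2) Put $h_n:=\mu_0u_n/n$, so that $h_{2n}=h_nw_n/2$. Recall that $w_1$
and $\nu_1\nu_2$ have valuation $1/2$. Hence $h_2$ is a unit, $v(w_2)=1$
and $v(w_4)\geq2$. So $h_4\in\OO$ and $h_8\equiv0$. For odd $n\geq3$ we
have $v(h_n)\geq1/2+(n-1)/4\geq1$. For all $n\geq3$ we have
$v(w_n)\geq1$, since $v(w_n)\geq3/4$ and $w_n\in\OO$. Doubling now gives
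$h_n\equiv0$ for all $n\neq1,2,4$.
\end{proof}

For a chart $D$, let $c_n(D)\in k$ be the $n$-th coefficient of
$D^*\omega$ modulo $\mm$. By the Eichler--Shimura relation, $\mathbf T_2$
acts on differentials modulo $2$ as the trace along Frobenius. So
\begin{equation}\label{cartier}
c_{2n}(D)=a_2\,c_n(D').
\end{equation}
Put
\[\xi(g):=c_1(\Delta g)\quad(g\in G),\qquad
\Xi:=\sum_{c\in\overline C}\xi(c)[c]\in k[\overline C].\]
This is well defined in case (a), because $i\in V_4$. The charts
$\Delta'$ and $\Delta\theta$ have the same image. Hence
$c_1(\Delta'g)=\kappa\,\xi(\theta g)$ for a cube root of unity $\kappa$.
Put $T:=\kappa[\theta]$.

The quotient $(x_1-x_2)/d$ lies in the fraction field of $\OO$. So we can
write $x_1-x_2=2^e\,r\,d/\mu_0$ with $e\in\Z$ and
$r\in\OO\setminus2\OO$. Lemma \ref{lem integrals} and (\ref{cartier})
give
\begin{align}
2^{-e}[c_0]\,(\mu_0/d)\,I(R)&\equiv r\,(1+ba_2T)\,\Xi,\label{IR}\\
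(\mu_0/d)\,I(H_0)&\equiv(\mu_0T+h_2a_2+h_4a_2^2T)\,\Xi.\label{IH}
\end{align}
The left sides lie in $\OO\otimes_W\mathcal R$, and the congruences are
modulo $\mm$.

For a chart $D$ and a line $U$ in the $3$-torsion of the Hesse cubic, put
$D_U(\mu):=D(\mu)/U$. This map is defined over $W[[\mu]]$. We identify
the lines on $\Delta$ and $\Delta'$ through the $2$-isogenies. Then
$H_U=\Delta'_U(\nu_1)-\Delta'_U(\nu_2)$. By Lemma \ref{lem integrals}(2),
every $(\mu_0/d)I(H_U)$ is integral, so the signs $\epsilon_U$ do not
matter modulo $\mm$.

The sum of $H_U$ over all four lines is $\mathbf T_3H_0$. In case (b),
the two lines outside $\mathcal U$ contribute $\pm H_0\gamma$ and
$\pm H_0\gamma^{-1}$. Therefore
\begin{equation}\label{twist}
(\mu_0/d)I(H)\equiv\Theta\cdot(\mu_0/d)I(H_0),\qquad
\Theta:=\begin{cases}a_3&\text{in case (a)},\\
a_3+[\gamma]+[\gamma]^{-1}&\text{in case (b)}.\end{cases}
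\end{equation}

\begin{lemma}\label{lem zero}
There is a finite set $\Sigma\subset k$, independent of $p$ and $E$, with
the following property. If $a_2\bmod\mm\notin\Sigma$, then
$\Theta\,\Xi^2=0$ for every integral $\omega\in\Pi$.
\end{lemma}

\begin{proof}
Write $(\mu_0/d)I(R)$ and $(\mu_0/d)I(H)$ in the basis $1,\mu_0$ of $\OO$
over $W$. By Lemma \ref{lem rank}, the determinant of the coordinates is
killed by every $\chi$, so it is zero. By (\ref{IR}), (\ref{IH}) and
(\ref{twist}), this gives
\[\mathcal D(a_2,T)\,\Theta\,\Xi^2=0\quad\text{in }k[\overline C].\]
Here $\mathcal D(X,Y)\in k[X,Y]$ is the determinant of the coordinates of
\[r(1+bXY)\quad\text{and}\quad\mu_0Y+h_2X+h_4X^2Y\]
in $\OO/2\OO=k\oplus k\mu_0$.

The polynomial $\mathcal D(X,\kappa)$ is not zero. Indeed, if $r$ is a
unit its constant term is nonzero. If $v(r)=1/2$, its coefficient of $X$
is nonzero, because $h_2$ is a unit.

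The elements $x_1,x_2$ are roots of $j(\mu)=j(E)$, so they have degree at
most $24$ over $\Q_2$. Hence $r$ and $b$ lie in a fixed finite extension
of $\Q_2$, and only finitely many polynomials $\mathcal D(X,\kappa)$ can
occur. Let $\Sigma$ be the set of all their roots. Since $T-\kappa$ is
nilpotent, $\mathcal D(a_2,T)$ is a unit when $a_2\bmod\mm\notin\Sigma$.
\end{proof}

\subsection{Conclusion.}

\begin{proof}[Proof of Theorem \ref{thm cartan}]
Choose $f$ by Lemma \ref{lem form} for the set $\Sigma$ of Lemma
\ref{lem zero}. Choose an integral $\omega\in\Pi$ that is nonzero modulo
$\mm$. We will show that it vanishes modulo $\mm$.

The coefficient of $[c]$ in $\Theta\Xi$ is $y(c)$, where
\[y(g):=\begin{cases}a_3\xi(g)&\text{in case (a)},\\
a_3\xi(g)+\xi(\gamma g)+\xi(\gamma^{-1}g)&\text{in case (b)}.\end{cases}\]
In characteristic $2$ we have
\[0=(\Theta\Xi)^2=\sum_{c\in\overline C/\langle\theta\rangle}
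\bigl(y(c)+y(\theta c)\bigr)^2[c^2],\]
and the elements $c^2$ in this sum are distinct. Hence $y(\theta)=y(1)$.
Applying this to all $G$-translates of $\omega$, we get
\begin{equation}\label{yinv}
y(\theta g)=y(g)\qquad(g\in G).
\end{equation}

We claim that $\xi(\theta g)=\xi(g)$ for all $g$. In case (a) this is
immediate, as $a_3\neq0$ in $k$.

In case (b), first let $U=\ker\gamma$. Then $\Delta_U$ is the composite
of $\Delta\gamma$ with a power series over $W$ that fixes $\mu_0$. Its
derivative at $0$ is therefore $1$ modulo $2$, and
$c_1(\Delta_Ug)=\xi(\gamma g)$. The same holds for $\bar\gamma$, which is
$\gamma^{-1}$ in $C$. Since the sum over all four lines is
$\mathbf T_3$, we obtain
\[y(g)=\sum_{U\in\mathcal U}c_1(\Delta_Ug).\]
The group $V_4$ permutes the four lines simply transitively, and it acts
on the disc with derivative $1$ modulo $2$. So for each of the two
elements $a\in V_4$ that exchange $\mathcal U$ with its complement,
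\[y(g)+y(ag)=a_3\xi(g).\]
As $\theta$ preserves $\mathcal U$, the element $a':=\theta^{-1}a\theta$
is one of these two. By (\ref{yinv}),
\[a_3\xi(\theta g)=y(\theta g)+y(\theta a'g)=y(g)+y(a'g)=a_3\xi(g).\]
This proves the claim.

Under left translation by $A_4$, the function $\xi$ transforms by a
character of order $3$. By the claim it is therefore invariant under all
$A_4$-conjugates of $\theta$. These are the $4$-cycles in case (a) and
the transpositions in case (b), so they generate $S_4$. Thus $\xi$ is
invariant under $A_4$, and so $\xi=0$.

Hence $c_1(D)=0$ for every chart $D$, and $c_2(D)=0$ by (\ref{cartier}).
So the reduction of $\omega$ vanishes to order at least $2$ at every
supersingular point. Put $n:=|\mathrm{PSL}_2(\F_p)|$. Each component of
$X$ has $n/12$ supersingular points, and its canonical class has degree
$n/6-n/p<2\cdot n/12$. Therefore $\omega\equiv0\pmod\mm$, a
contradiction.
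\end{proof}

\begin{remark}
The argument needs a Frey curve that has CM at the Catalan solution, and
this is where the factor $3$ in the exponent of (\ref{main}) is used. For
$x^2+y^3=z^p$ the Catalan solution gives the curve 864b1, which has no
CM. Our method does not apply to that curve.
\end{remark}

\end{document}
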